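\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,amsthm}

\def\eps{\varepsilon}
\def\tO{\widetilde O}
\def\cR{\mathcal{R}}
\def\rmax{r_{\max}}
\def\Prune{\textup{\textsf{Prune}}}
\def\Thin{\textup{\textsf{Thin}}}
\def\Match{\textup{\textsf{Match}}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]

\begin{document}

\title{A Deterministic Near-linear-time Approximation Scheme for Counting Knapsack Solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
The counting knapsack problem asks how many subsets of $n$ given nonnegative
integers have sum at most $C$. We show that this number can be approximated
deterministically, to relative error $\eps$, in time $\tO(n\eps^{-2})$. The best
earlier deterministic bound, due to Jin, Park and Saha, is
$\tO(n^{12/5}\eps^{-7/5})$, and near-linear time had been reached only with
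randomization. A second algorithm takes time
$\tO(n^{3/2}\eps^{-1}\min\{n,\log^2C\})$. Together, the two improve the earlier
deterministic bounds by a factor of at least $\sqrt n$ for every $\eps$, up to
logarithms. The main tool is a way to compress many counting functions at once
so that their errors do not add up.
\end{abstract}

\section{Introduction}

Most approximate counting algorithms depend on random sampling. For a few
\#P-hard problems the sampling can be removed, but the resulting algorithms tend
to be much slower than the randomized ones. It is natural to ask whether this
loss is necessary, and counting knapsack solutions is a good test case, since
both kinds of algorithms have been refined for many years.

An instance consists of nonnegative integer weights $w_1,\dots,w_n$ and an
integer capacity $C$. The task is to estimate the number $Z$ of subsets of the
items whose total weight is at most $C$.\footnote{We use the word RAM with
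multiplication and division and with words of $\Theta(\log(n/\eps)+\log C)$
bits, as in \cite{CMMZ}. The output is a floating-point number. The notation
$\tO$ hides powers of $\log(n/\eps)$, and never a function of $C$.}

The first fully polynomial randomized scheme was the Markov chain algorithm of
Morris and Sinclair \cite{MS}. Dyer \cite{Dyer} combined dynamic programming
with rejection sampling to get time $\tO(n^{5/2}+n^2\eps^{-2})$. This was
lowered to $\tO(n^{3/2}\eps^{-2})$ by Feng and Jin \cite{FJ}, to
$\tO(n\eps^{-2})$ by Jin, Park and Saha \cite{JPSrand}, and recently to
$O_\delta(n+\eps^{-1-\delta})$, for any fixed $\delta>0$, by Chen, Ma, Mao and
Zhang \cite{CMMZ}.

Deterministic schemes have lagged behind. The first ones are due to
\v{S}tefankovi\v{c}, Vempala and Vigoda \cite{SVV}, whose algorithm takes time
$O(n^3\eps^{-1}\log(n/\eps))$, and to Gopalan, Klivans and Meka \cite{GKM}; see
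\cite{RT,Halman} for refinements. Gawrychowski, Markin and Weimann \cite{GMW}
used divide and conquer to reach $\tO(n^{5/2}\eps^{-3/2})$. The closest earlier
work is that of Jin, Park and Saha \cite{JPS}, who added a deterministic
balancing argument and reached $\tO(n^{12/5}\eps^{-7/5})$. They asked whether
the dependence on $n$ can be made near-quadratic or subquadratic, or whether
there is a barrier to doing so.

These deterministic algorithms share an obstacle. They store the number of
solutions for a group of items, as a function of the capacity, rounded to
within a factor $1+\eta$. If $N$ groups are rounded, the errors multiply, and
$\eta$ has to be about $\eps/N$. This makes the tables long.

We also divide the items into groups and merge the groups in pairs, as in
\cite{GMW}, but our $\eta$ is $\eps$ divided by a polylogarithm, however many
groups there are. Fix a length $r$. We split the distribution of subset weights
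of each group into a \emph{clustered} part, which lies in a few intervals of
length $r$, and a \emph{spread} part, whose cumulative mass grows slowly from
one such interval to the next. In each interval the clustered part is replaced
by a few points with the same low moments. Doing this in all groups is
essentially no worse than moving the capacity once, by $r$ times a logarithm.
The spread part is rounded in the usual way, and this error is charged only to
the solutions that use it. We then choose $r$ so that a typical solution uses
only logarithmically many spread parts at scale $r$, but uses at least one at
scale $r/2$. The first property keeps the rounding error small. The second
implies that moving the capacity hardly changes the number of solutions.

Several ingredients are borrowed. To say what a typical solution is we use
exponential tilting, which was applied to this problem in \cite{JPSrand,CMMZ}.
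Tilting shows that a group of $m$ items needs a table of only
$\tO(\sqrt m/\eta)$ entries; a similar saving comes from the balancing lemma of
\cite{JPS}. Reducing a measure piece by piece while keeping its moments is an
application of Carath\'eodory's theorem, known in numerical integration as
recombination \cite{LL}. A distinction between structured and spread-out sums
also drives \cite{CMMZ}, where it comes from an inverse Littlewood--Offord
theorem. What is new here is the splitting rule, the choice of scale, and the
proof that the errors do not accumulate. No structure theorem is needed.

We prove the following.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that, given a knapsack instance with $n$
items and $Z$ solutions and given $\eps\in(0,1)$, computes a number $Z'$ with
$(1-\eps)Z\le Z'\le Z$ in time $\tO(n\eps^{-2})$.
\end{theorem}

The dependence on $n$ is optimal up to logarithms, and this answers the
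question of \cite{JPS}. For very small $\eps$ a linear dependence on
$\eps^{-1}$ is preferable, and the same tools provide it.

\begin{theorem}\label{thm:small}
For $C\ge2$, a number $Z'$ as in Theorem~\ref{thm:main} can also be computed
deterministically in time $\tO(n^{3/2}\eps^{-1}\min\{n,\log^2C\})$.
\end{theorem}

Since $\min\{n\eps^{-2},n^{5/2}\eps^{-1}\}\le n^{19/10}\eps^{-7/5}$, the better
of our two bounds gains a factor of at least $\sqrt n$ over both \cite{SVV} and
\cite{JPS}, up to logarithms, for all $n$, $\eps$ and $C$. When the weights have
polylogarithmically many bits, Theorem~\ref{thm:small} gives time
$\tO(n^{3/2}\eps^{-1})$. Theorem~\ref{thm:main} matches the randomized bound of
\cite{JPSrand}. We do not match the dependence on $\eps$ of the randomized
algorithm of \cite{CMMZ}.

\section{Algorithm}
\label{sec:algorithm}

This section describes the algorithms and derives the theorems from seven
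lemmas, whose proofs are in Section~\ref{sec:proofs}. Items heavier than $C$ can
be deleted, and each item of weight zero doubles $Z$. After disposing of
trivial cases we may therefore assume $n,C\ge2$ and $1\le w_i\le C$. Put
\[
L:=\lceil c\log_2(n/\eps)\rceil,\qquad \kappa:=2^{-L}.
\]
Here $c\ge16$ is an absolute constant, so large that $1/\kappa$ exceeds each of
the finitely many fixed polynomials in $n$, $1/\eps$ and $L$ that arise below.
The implied constants in our bounds on table sizes do not depend on $c$. The
accuracy $\eta$ of a single rounding is chosen later. It always satisfies
$\kappa\le\eta\le1/(100L)$, so that
\[
g:=(1+\eta)^{4L+1}\le e^{5L\eta}\le2.
\]

A \emph{measure} is a nonnegative function $\sigma$ on the integers with finite
support. The points of the support are its \emph{atoms}, and $|\sigma|$ is its
total mass. We write
\[
F_\sigma(t):=\sum_{x\le t}\sigma(x),\qquad
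\widehat\sigma(s):=\sum_x\sigma(x)e^{-sx}.
\]
Convolution satisfies $\widehat{\sigma*\tau}=\widehat\sigma\,\widehat\tau$ and
$F_{\sigma*\tau}(t)=\sum_y\tau(y)F_\sigma(t-y)$. In particular, an inequality
$F_\sigma\le aF_{\sigma'}$ survives convolution with any measure. For
$I\subseteq[n]$, let $\xi_I(x)$ be the number of subsets of $I$ of weight $x$,
and let $M_I(s):=\widehat{\xi_I}(s)=\prod_{i\in I}(1+e^{-sw_i})$. Then
$Z=F_{\xi_{[n]}}(C)$.

We first choose a tilt $\lambda$ for which the Chernoff bound on $Z$ loses only
a factor $O(n)$. An estimate of this kind appears in \cite{CMMZ}.

\begin{lemma}\label{lem:tilt}
In time $\tO(n)$ one can find an integer $b\in[1,n]$ such that $\lambda:=b/C$
satisfies $U:=e^{\lambda C}M_{[n]}(\lambda)\le30nZ$.
\end{lemma}

Thus additive errors of order $\kappa U$ are negligible. Each measure below is
attached to a set $I$ of items. Its \emph{share} is
$\|\sigma\|:=\widehat\sigma(\lambda)/M_I(\lambda)$, and the share of an atom $x$
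is $\sigma(x)e^{-\lambda x}/M_I(\lambda)$. If $\sigma_1,\dots,\sigma_N$ are
attached to sets that partition $[n]$, then Markov's inequality gives
\begin{equation}\label{markov}
F_{\sigma_1*\dots*\sigma_N}(t)\le e^{\lambda(t-C)}\,U\prod_{v=1}^N\|\sigma_v\|.
\end{equation}
Call $\sigma$ \emph{admissible} for $I$ if $\widehat\sigma(s)\le M_I(s)$ for all
$s\in(0,2\lambda]$. An admissible measure has share at most $1$. The convolution
of admissible measures for disjoint sets is admissible for their union.

We now define four operations on measures.

\paragraph{Pruning.}
Let $\rho$ be admissible and given as a list of at most $T$ pairs (position,
mass). The operation $\Prune(\rho)$ sorts the list, merges equal positions, and
rounds each mass down with relative error at most $\kappa$. It then deletes all
atoms of share below $\kappa$, but none whose share in $\rho$ was at least
$2\kappa$. The result $\nu$ satisfies
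\begin{equation}\label{prune}
\nu\le\rho,\qquad\|\rho-\nu\|\le2\kappa T.
\end{equation}
An admissible measure whose atoms all have share at least $\kappa$ is called
\emph{pruned}.

\begin{lemma}\label{lem:window}
If $\nu$ is pruned for a set of $m\ge1$ items and has leftmost atom $x_1$, then
$|\nu|\le e^{5L\sqrt m}\,\nu(x_1)$.
\end{lemma}

\paragraph{Thinning.}
This is the usual geometric rounding, in the form used in \cite{GMW}. The
operation $\Thin(\sigma)$ marks the leftmost atom $x_1$ and scans to the right.
It marks an atom if $F_\sigma$ has grown by a factor of at least $1+\eta/2$
since the last mark, and does not if the factor is below $1+\eta/4$. Either
choice is allowed in between. Each marked atom receives the mass lying after
the previous mark, up to and including itself, rounded down with relative error
at most $\eta/4$. The mass after the last mark is dropped. The result $\sigma'$
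has $O(1+\eta^{-1}\ln(|\sigma|/\sigma(x_1)))$ atoms, and
\begin{equation}\label{thin}
F_\sigma/(1+\eta)\le F_{\sigma'}\le F_\sigma.
\end{equation}
Since $\widehat\sigma(s)=s\int e^{-st}F_\sigma(t)\,dt$, we also have
$\widehat{\sigma'}(s)\le\widehat\sigma(s)$ for $s>0$.

\paragraph{Splitting.}
Let $\nu$ be pruned and let $r>0$. Divide the atoms into \emph{cells}
$D_1,D_2,\dots$ as follows: $x_j$ is the leftmost atom not in an earlier cell,
and $D_j$ consists of the atoms in $[x_j,x_j+r]$. Put $B_0:=\kappa\nu(x_1)$. For
$j=1,2,\dots$ choose $\theta_j\in(0,1]$ such that
\begin{equation}\label{split}
\theta_j\nu(D_j)\le\eta B_{j-1},
\qquad\text{and}\qquad
\theta_j=1\ \text{ or }\ \theta_j\nu(D_j)\ge\tfrac12\eta B_{j-1},
\end{equation}
and put $B_j:=B_{j-1}+\theta_j\nu(D_j)$. Specifically, we compute
$\frac34\eta B_{j-1}/\nu(D_j)$ with relative error at most $1/10$ and take the
minimum of this value and $1$. The \emph{spread part} $\omega$ equals
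$\theta_j\nu$ on $D_j$, and the \emph{clustered part} is $\alpha:=\nu-\omega$.
Note that the computation depends on $r$ only through the cells. (All our
operations send the zero measure to zero.)

\begin{lemma}\label{lem:split}
Let $\nu$ be pruned for a set $I$ of $m\ge1$ items, and let
$\nu=\alpha+\omega$ be its split at scale $r$.
\begin{enumerate}
\item[(a)] The measure $\alpha$ is supported on $O(L\sqrt m/\eta)$ cells, and
$\Thin(\omega)$ has $O(L\sqrt m/\eta)$ atoms.
\item[(b)] If $\lambda r\ge2\eta$, then $\|\omega\|\le2\kappa$.
\item[(c)] If $Q$ is admissible for $[n]\setminus I$ and $t\le C+1/\lambda$,
then
\[
F_{\omega*Q}(t)\le g\,F_{\omega*Q}(t-4Lr)+3\kappa U.
\]
\end{enumerate}
\end{lemma}

\paragraph{Matching moments.}
We only use scales in $\cR:=\{\frac12,1,2,4,\dots,\rmax\}$, where $\rmax$ is the
first number in this sequence with $\lambda\rmax\ge2\eta$. Let $R_{1/2}:=0$, and
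let $R_r:=Lr$ for the other scales. For those other scales $\lambda r<4\eta$,
and hence $\lambda(R_r+r)\le1$. Let $V_r$ be a sum of $L$ independent variables,
each uniform on $[0,R_r/L]$. The smoothed distribution function
$F^r_\sigma(t):=\mathbb{E}\,F_\sigma(t-V_r)$ satisfies
\begin{equation}\label{sandwich}
F_\sigma(t-R_r)\le F^r_\sigma(t)\le F_\sigma(t).
\end{equation}
It is used only in the analysis. The operation $\Match$ keeps at most $L$ atoms
of $\alpha$ in each cell, and reweights them so as to nearly preserve the first
$L$ moments of the cell.

\begin{lemma}\label{lem:match}
In the setting of Lemma~\ref{lem:split}, suppose that $r\in\cR$ and that $\nu$
has $T\le2^L$ atoms. In time $\tO(T)$ one can compute a measure
$\alpha'=\Match(\alpha)$ with $O(L^2\sqrt m/\eta)$ atoms such that
$\widehat{\alpha'}\le\widehat\alpha$ on $(0,2\lambda]$ and
\[
\big|F^r_{\alpha'*Q}(t)-F^r_{\alpha*Q}(t)\big|\le3\kappa U
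\]
whenever $Q$ is admissible for $[n]\setminus I$ and $t\le C+R_r$.
\end{lemma}

It remains to choose the scale. Suppose that $[n]$ is partitioned into nonempty
groups $I_1,\dots,I_N$ with pruned measures $\nu_1,\dots,\nu_N$. Let $\Gamma(r)$
be the sum of the shares of their spread parts at scale $r$. Call $r\in\cR$
\emph{good} if
\[
\Gamma(r)\le2L,\qquad\text{and}\qquad r=\tfrac12\ \text{ or }\ \Gamma(r/2)\ge L.
\]

\begin{lemma}\label{lem:scale}
A good scale exists. If the $\nu_v$ have $T\le2^L$ atoms in total, one can be
found in time $\tO(n+T)$.
\end{lemma}

The next lemma is the heart of the matter: its multiplicative error does not
depend on $N$.

\begin{lemma}\label{lem:level}
Let $r$ be good, let $\nu_v=\alpha_v+\omega_v$ be the splits at scale $r$, and
let $\nu'_v:=\Match(\alpha_v)+\Thin(\omega_v)$. Then each $\nu'_v$ is
admissible, and the measures $P:=\nu_1*\dots*\nu_N$ and
$P':=\nu'_1*\dots*\nu'_N$ satisfy
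\[
g^{-2}F_P(C)-10n\kappa U\le F_{P'}(C)\le g\,F_P(C)+10n\kappa U.
\]
\end{lemma}

The algorithm for Theorem~\ref{thm:main} is as follows.

\begin{center}
\fbox{\parbox{4.7in}{
{\bf CountByMerging}

\smallskip
Input: $w_1,\dots,w_n$, $C$ and $\eps$.
\begin{enumerate}
\item Find $\lambda$ by Lemma~\ref{lem:tilt} and set $\eta=\eps/(100L^2)$.
\item Make each item $v$ a group, with measure $\rho_v=\xi_{\{v\}}$.
\item While there is more than one group:
\begin{enumerate}
\item set $\nu_v=\Prune(\rho_v)$ for every group $v$;
\item find a good scale $r$;
\item split each $\nu_v$ at scale $r$, and set\\
$\nu'_v=\Match(\alpha_v)+\Thin(\omega_v)$;
\item pair up the groups and replace each pair $u,v$ by its union, with measure
$\nu'_u*\nu'_v$. A group $v$ that is left over keeps the measure $\nu'_v$.
\end{enumerate}
\item Let $\rho$ be the remaining measure and let $A=F_\rho(C)$. Output
$Z'=(1-\eps/3)A$, computed with relative error at most $\eps/100$.
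\end{enumerate}
}}
\end{center}

We check that $Z'$ has the required accuracy. There are
$\ell=\lceil\log_2n\rceil\le L$ rounds, and all measures remain admissible. By
Lemmas~\ref{lem:split}(a) and~\ref{lem:match}, $\nu'_v$ has
$O(L^2\sqrt{|I_v|}/\eta)$ atoms. So $\nu'_u*\nu'_v$ is a list of
$O(L^4(|I_u|+|I_v|)/\eta^2)$ pairs, and in every round the lists have total
length at most
\begin{equation}\label{size}
T=O(nL^4/\eta^2)=O(nL^8/\eps^2).
\end{equation}

Let $A_d$ be the distribution function, evaluated at $C$, of the convolution of
all the measures present after $d$ rounds. Then $A_0=Z$ and $A_\ell=A$. Pruning
the groups one at a time and applying \eqref{markov} and \eqref{prune}, we see
that step 3(a) lowers this value by at most $2\kappa TU$ and does not raise it.
Step 3(d) does not change it. By Lemma~\ref{lem:level},
\[
g^{-2}A_{d-1}-E\le A_d\le gA_{d-1}+E,
\qquad\text{where } E:=(10n+2T)\kappa U.
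\]
Hence $g^{-2\ell}Z-\ell E\le A\le g^{\ell}(Z+\ell E)$. We have
$g^{2\ell}\le e^{10L^2\eta}=e^{\eps/10}$. Also $\ell E\le\eps Z/100$, by
Lemma~\ref{lem:tilt} and the choice of $c$. It follows that
\begin{equation}\label{goal}
(1-\eps/4)Z\le A\le(1+\eps/4)Z,
\end{equation}
and therefore $(1-\eps)Z\le Z'\le Z$.

\subsection{Running Time}

Every position is the weight of a subset, so it is at most $nC$ and fits in
$O(1)$ words. Masses are stored in floating point, with mantissas and exponents
of $O(L)$ bits. Such exponents suffice because every atom of a pruned measure
has mass between $\kappa$ and $2^ne^{n^2}$, and one round changes exponents by
at most a polynomial in $n$ and $L$. The mantissas are long enough that sums of
up to $2^L$ nonnegative terms have relative error at most $\kappa^2$. The only
subtraction of masses outside $\Match$ is $\alpha=(1-\theta_j)\nu$. There
$\theta_j$ is an exactly stored number, so this too is computed with small
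relative error.

To estimate the share of an atom we evaluate its logarithm,
\[
\ln\sigma(x)-bx/C-\sum_{i\in I}\ln(1+e^{-bw_i/C}),
\]
with additive error at most $\kappa$. This needs only $O(L)$ leading bits of
$x/C$ and of the $w_i/C$, and the last sum is computed once per group. The
definitions of pruning, thinning and splitting leave room for all these errors,
so each of them takes time polynomial in $L$ per atom.

By \eqref{size} and Lemmas~\ref{lem:match} and~\ref{lem:scale}, a round takes
time $\tO(T)$, with the convolutions formed by listing all pairs of atoms.
There are $O(\log n)$ rounds, so the total is $\tO(n\eps^{-2})$. This proves
Theorem~\ref{thm:main}.

\subsection{Linear Dependence on $1/\eps$}

The factor $\eps^{-2}$ comes from convolving two long lists. To avoid it we add
the items one at a time. Let $K:=\lceil\log_2C\rceil+2$. In both cases below we
compute a number $A$ satisfying \eqref{goal} and finish as in step 4 above.

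Suppose first that $n\le K^2$. Take $\eta=\eps/(100Ln)$, start from
$\sigma=\xi_\emptyset$, and for $i=1,\dots,n$ replace $\sigma$ by
$\Thin(\Prune(\sigma*\xi_{\{i\}}))$. By Lemma~\ref{lem:window} the lists have
length at most $T=O(L\sqrt n/\eta)$. By \eqref{markov}, \eqref{prune} and
\eqref{thin}, the final value $A=F_\sigma(C)$ lies between
$(1+\eta)^{-n}Z-2n\kappa TU$ and $Z$, which gives \eqref{goal}. The time is
$\tO(nT)=\tO(n^{5/2}\eps^{-1})$.

Now suppose that $n>K^2$. Take $\eta=\eps/(100LK)$, and let $r_0<\dots<r_J$ be
the scales in $\cR$. Since $\lambda\ge1/C$, we have $J<K$. We keep one measure
for each scale, and move mass to the next scale when it becomes spread.

\begin{center}
\fbox{\parbox{4.7in}{
{\bf CountByScales}
\begin{enumerate}
\item Set $\sigma_0=\xi_\emptyset$ and $\sigma_1=\dots=\sigma_J=0$.
\item For $i=1,\dots,n$, convolve every $\sigma_j$ with $\xi_{\{i\}}$, and then
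for $j=0,\dots,J$:
\begin{enumerate}
\item split $\Prune(\sigma_j)$ at scale $r_j$ into $\alpha+\omega$;
\item set $\sigma_j=\Match(\alpha)$;
\item if $j<J$, add $\Thin(\omega)$ to $\sigma_{j+1}$.
\end{enumerate}
\item Return $A=\sum_jF_{\sigma_j}(C)$.
\end{enumerate}
}}
\end{center}

Steps 2(a)--(c) never increase $\sum_j\widehat{\sigma_j}$ on $(0,2\lambda]$, so
during iteration $i$ every $\sigma_j$ is admissible for $[i]$. By
Lemmas~\ref{lem:split}(a) and~\ref{lem:match}, every list has length at most
$T=O(L^2\sqrt n/\eta)$. The time is thus $\tO(nKT)=\tO(n^{3/2}K^2\eps^{-1})$.

\begin{lemma}\label{lem:sweep}
With $E':=nK(4T+12)\kappa U$, the value returned by {\bf CountByScales}
satisfies $g^{-2J}(Z-E')\le A\le g^{J}(Z+E')$.
\end{lemma}

Here $g^{2J}\le e^{10LK\eta}=e^{\eps/10}$. Since $K\le\sqrt n$, the choice of
$c$ ensures $E'\le\eps Z/100$. So \eqref{goal} holds, and
Theorem~\ref{thm:small} follows.

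\section{Proofs of Lemmas}
\label{sec:proofs}

We take the lemmas in the order in which they were stated. The first two
concern the tilt.

\begin{proof}[Proof of Lemma~\ref{lem:tilt}]
Write $M=M_{[n]}$. We first show that $e^{sC}M(s)\le4nZ$ for some $s\ge0$. If
$Z\ge2^{n-1}$, take $s=0$. Otherwise let $\mu_s$ be the product distribution
that gives a subset $S$ probability $e^{-sw(S)}/M(s)$, where $w(S)$ is its
weight. The probability that $w(S)\le C$ is below $1/2$ at $s=0$ and tends to
$1$ as $s\to\infty$. Fix $s$ at which it equals $1/2$.

Draw $X$ and $Y$ independently from $\mu_s$. Let $H_i$ agree with $Y$ on the
first $i$ items and with $X$ on the others. With probability $1/4$ we have
$w(X)\le C<w(Y)$. In that case $w(H_{i-1})\le C<w(H_i)$ for some $i$, which
forces $i\in Y$ and $C-w_i<w(H_{i-1})\le C$. The set $H_{i-1}$ has law $\mu_s$
and is independent of the event $i\in Y$. So for a given $i$ these two
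conditions hold with probability at most
\[
e^{-sw_i}\sum_{S:\,C-w_i<w(S)\le C}\frac{e^{-sw(S)}}{M(s)}
\le\frac{Z}{e^{sC}M(s)}.
\]
Summing over $i$ gives the claim.

Now let $\varphi(y):=y+\ln M(y/C)$. This function is convex, $\varphi'\le1$,
$\varphi(y)\ge y$ and $\varphi(0)<n$. Its minimum over $y\ge0$ is therefore
attained in $[0,n]$, and some integer in $[1,n]$ has value within $1$ of the
minimum. The difference $\Delta(y):=\varphi(y+1)-\varphi(y)$ can be evaluated to
within $1/n$ in time $\tO(n)$. Binary search on the sign of this estimate finds
an integer $b\in[1,n]$ such that $\Delta(b-1)\le1/n$ unless $b=1$, and
$\Delta(b)\ge-1/n$ unless $b=n$. By convexity, $\varphi(b)\le\varphi(y)+1$ for
every integer $y\in[1,n]$. Hence $U=e^{\varphi(b)}\le4e^2nZ\le30nZ$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:window}]
Let $I$ be the set of items and let $a:=-(\ln M_I)'(\lambda)$. For
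$s\ge\lambda/2$,
\[
(\ln M_I)''(s)\le\sum_{i\in I}w_i^2e^{-sw_i}\le m/s^2\le4m/\lambda^2.
\]
Let $x$ be an atom and let $s=\lambda\pm\lambda/(2\sqrt m)$. Admissibility gives
$\nu(x)e^{-sx}\le M_I(s)$. By Taylor's theorem,
\[
\kappa\le\frac{\nu(x)e^{-\lambda x}}{M_I(\lambda)}
\le e^{(s-\lambda)x}\frac{M_I(s)}{M_I(\lambda)}
\le\exp\big((s-\lambda)(x-a)+\tfrac12\big).
\]
Choosing the sign so that $(s-\lambda)(x-a)\le0$, we get
$\lambda|x-a|\le2L\sqrt m$. So the rightmost atom $x^*$ satisfies
$\lambda(x^*-x_1)\le4L\sqrt m$. Finally, $|\nu|\le e^{\lambda x^*}M_I(\lambda)$
and $\nu(x_1)\ge\kappa e^{\lambda x_1}M_I(\lambda)$, and the ratio of these
bounds is at most $e^{5L\sqrt m}$.
\end{proof}

Next we establish the properties of the spread and clustered parts.

\begin{proof}[Proof of Lemma~\ref{lem:split}]
(a) By Lemma~\ref{lem:window}, every $B_j$ is at most
$B_0+|\nu|\le e^{6L\sqrt m}B_0$. If $\alpha(D_j)>0$, then $\theta_j<1$, and
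\eqref{split} gives $B_j\ge(1+\eta/2)B_{j-1}$. This can happen only
$O(L\sqrt m/\eta)$ times. Also, either $\theta_1=1$ or
$\theta_1\ge\eta B_0/(2|\nu|)\ge e^{-7L\sqrt m}$, where we used $\eta\ge\kappa$.
Hence $|\omega|\le e^{12L\sqrt m}\omega(x_1)$, which gives the bound on
$\Thin(\omega)$.

(b) By \eqref{split}, $B_j\le(1+\eta)B_{j-1}$ and
$\omega(D_j)\le\eta(1+\eta)^{j-1}B_0$. The atoms of $D_j$ are at least
$x_1+(j-1)r$. Therefore
\[
\widehat\omega(\lambda)
\le\eta B_0e^{-\lambda x_1}\sum_{i\ge0}e^{(\eta-\lambda r)i}
\le\frac{\eta}{1-e^{-\eta}}B_0e^{-\lambda x_1}
\le2\kappa\nu(x_1)e^{-\lambda x_1}\le2\kappa M_I(\lambda).
\]

(c) Let $\beta$ be the measure with a single atom, of mass $B_0$ at $x_1$, so
that $\|\beta\|\le\kappa$. We claim that for every real $u$,
\begin{equation}\label{growth}
F_\omega(u)\le g\,F_\omega(u-4Lr)+F_\beta(u).
\end{equation}
Put $u'=u-4Lr$. The claim is clear if $u<x_1$ or if no atom exceeds $u'$.
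Otherwise let $D_j$ be the first cell with an atom exceeding $u'$. Then
$B_{j-1}\le B_0+F_\omega(u')$. The cell $D_{j+1}$ starts after $u'$, and
consecutive cells start more than $r$ apart. So no cell after $D_{j+4L}$ has an
atom at or below $u$. Extending the sequence $B_j$ by a constant after the last
cell, we obtain
\[
B_0+F_\omega(u)\le B_{j+4L}\le gB_{j-1}\le g\big(B_0+F_\omega(u')\big).
\]
Since $g\le2$, this gives \eqref{growth}. Now convolve with $Q$, and note that
$F_{\beta*Q}(t)\le e\kappa U$ by \eqref{markov}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:match}]
If $r=1/2$, every cell is a single atom. We let $\alpha'$ be $\alpha$ with its
masses rounded down with relative error at most $\kappa$, and the claims follow
from Lemma~\ref{lem:split}(a) and \eqref{markov}.

Assume $r>1/2$ and fix a cell $D=D_j$ with $\alpha(D)>0$. Call a function $h$
\emph{tame} if, on $[x_j,x_j+r]$, its $(L-1)$st derivative is Lipschitz and
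$|h^{(i)}|\le(2/r)^i$ for $0\le i\le L$ (almost everywhere for $i=L$). We
construct $\alpha'$ on at most $L$ atoms of $D$ so that every tame $h$ satisfies
\begin{equation}\label{tame}
\Big|\sum_{x\in D}h(x)\big(\alpha'(x)-\alpha(x)\big)\Big|\le\kappa\,\alpha(D).
\end{equation}

Let $\delta:=\kappa/100$. First round the masses down to multiples of a common
power of two, of order $\delta\alpha(D)/T$, losing at most $\delta\alpha(D)$ in
total. In this unit the masses are integers of $O(L)$ bits. Give each atom $x$
the coordinate $z(x)\in[0,1]$ obtained by rounding $(x-x_j)/r$ down to a
multiple of $2^{-2L}$. Among atoms with the same coordinate, move all the mass
to one of them.

Now insert these atoms one at a time into a list. Whenever the list has $L+1$
atoms, the vectors $(1,z,\dots,z^{L-1})$ of their coordinates have a linear
dependence. Its coefficients sum to zero, so they have both signs. Subtract a
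multiple of it from the masses so that one mass vanishes and none becomes
negative, and delete the atoms of mass zero. This preserves the moments of $z$
of orders $0,\dots,L-1$. After each step, the masses are the unique solution of
a Vandermonde system on at most $L$ distinct points, whose right side consists
of the moments of the atoms inserted so far. By Cramer's rule they are rationals
with $L^{O(1)}$ bits. Each step can thus be done exactly in time $L^{O(1)}$. Let
$\alpha''$ be the final list.

Let $h$ be tame, and let $p$ be the Taylor polynomial of degree $L-1$ of
$z\mapsto h(x_j+rz)$ at $0$. For $x\in D$, since $L\ge16$,
\[
|h(x)-p(z(x))|\le2\cdot2^{-2L}+2^L/L!\le3\delta.
\]
The sum of $p(z(x))$ is the same under $\alpha''$ as under the rounded masses.
So the sums of $h$ under $\alpha''$ and under $\alpha$ differ by at most
$7\delta\alpha(D)$. Define $\alpha'$ on $D$ by multiplying $\alpha''$ by
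$1-20\delta$ and rounding down to floating point with relative error at most
$\delta$. Then \eqref{tame} holds.

For $0<s\le2\lambda$ we have $sr\le1$, so $h(x)=e^{-s(x-x_j)}$ is tame and is at
least $1/e$ on $D$. Its sum under $\alpha''$ is therefore at most
$1+7e\delta\le1+20\delta$ times its sum under $\alpha$, and its sum under
$\alpha'$ is at most its sum under $\alpha$. Adding over the cells gives
$\widehat{\alpha'}(s)\le\widehat\alpha(s)$. The bound on the number of atoms
follows from Lemma~\ref{lem:split}(a).

Finally, let $h(x):=\Pr[x+V_r\le t]$, so that
$F^r_{\sigma*Q}(t)=\sum_yQ(y)\sum_x\sigma(x)h(x+y)$ for any $\sigma$.
Differentiating a convolution with the uniform density on $[0,r]$ gives a
difference quotient with step $r$. Hence, for $i\le L$, the derivative $h^{(i)}$
is $r^{-i}$ times an $i$th finite difference of a function with values in
$[0,1]$, and every translate of $h$ is tame. Moreover $h(\cdot+y)$ vanishes on
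$D_j$ if $y>t-x_j$. By \eqref{tame} and \eqref{markov},
\begin{align*}
\big|F^r_{\alpha'*Q}(t)-F^r_{\alpha*Q}(t)\big|
&\le\kappa\sum_j\alpha(D_j)F_Q(t-x_j)\\
&\le\kappa F_{\alpha*Q}(t+r)\le\kappa e^{\lambda(R_r+r)}U\le3\kappa U.\qedhere
\end{align*}
\end{proof}

We turn to the choice of scale and to the key lemma.

\begin{proof}[Proof of Lemma~\ref{lem:scale}]
To \emph{test} a scale $r$, split all the measures and estimate $\Gamma(r)$ to
within $1$. The scale passes if the estimate is at most $L+1$, and fails
otherwise. A test takes time $\tO(n+T)$. Passing implies $\Gamma(r)\le2L$, and
failing implies $\Gamma(r)\ge L$. By Lemma~\ref{lem:split}(b),
$\Gamma(\rmax)\le2n\kappa$, so $\rmax$ passes. If $1/2$ passes, it is good.
Otherwise it suffices to find a passing scale $r$ such that $r/2$ fails.

To make the search independent of $C$, recall that a test depends only on the
cells. The cells at scales $r/2$ and $r$ coincide unless two atoms of some
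$\nu_v$ are at a distance in $(r/2,r]$. In that case $d\le r<2Td$, where $d$ is
the largest gap between consecutive atoms from the one to the other. List $1/2$
together with all $r\in\cR$ that satisfy $d\le r<2Td$ for some gap $d$ between
consecutive atoms of some $\nu_v$. This list has $O(TL)$ entries and can be
built and sorted in time $\tO(T)$, since the leading bit of a word can be found
in constant time \cite{FW}.

Every scale has the same outcome as the largest listed scale not exceeding it.
So the first listed scale fails and the last one passes. Binary search, which
needs no monotonicity for this purpose, finds with $O(L)$ tests two consecutive
listed scales $r^-<r$ such that $r^-$ fails and $r$ passes. Then $r/2$ fails as
well, and $r$ is good.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:level}]
Write $\alpha'_v=\Match(\alpha_v)$, $\omega'_v=\Thin(\omega_v)$ and $R=R_r$.
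Neither operation increases the transform on $(0,2\lambda]$, so
$\alpha_v+\omega'_v$ and $\nu'_v$ are admissible. Let $P_1$ be the convolution
of the measures $\alpha_v+\omega'_v$.

\emph{Step 1: thinning.} We show that $F_{P_1}\le F_P$ everywhere, and that
\begin{equation}\label{step1}
F_{P_1}(t)\ge g^{-1}F_P(t)-\kappa U\qquad\text{for }t\le C.
\end{equation}
The upper bound follows from \eqref{thin}. For the lower bound, expand $P$ as a
sum over sets $S\subseteq[N]$, where the term for $S$ has the factor $\omega_v$
for $v\in S$ and the factor $\alpha_v$ for $v\notin S$. Expand $P_1$ in the same
way. If $|S|\le4L$, thinning lowers the distribution function of the term by a
factor of at most $(1+\eta)^{4L}\le g$. By \eqref{markov}, the terms with
$|S|>4L$ contribute to $F_P(t)$ at most
\[
2^{-4L}U\prod_v\big(\|\alpha_v\|+2\|\omega_v\|\big)
\le2^{-4L}U\prod_v\big(1+\|\omega_v\|\big)
\le2^{-4L}e^{2L}U\le\kappa U.
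\]
Here we used $\|\alpha_v\|+\|\omega_v\|\le1$ and $\Gamma(r)\le2L$. This proves
\eqref{step1}.

\emph{Step 2: matching moments.} Pass from $P_1$ to $P'$ by replacing $\alpha_v$
with $\alpha'_v$ for one $v$ at a time. The convolution of the other factors is
admissible each time. So Lemma~\ref{lem:match} gives
$|F^r_{P'}(t)-F^r_{P_1}(t)|\le3n\kappa U$ for $t=C$ and for $t=C+R$. By
\eqref{sandwich}, $F^r_{P'}(C)\le F_{P'}(C)\le F^r_{P'}(C+R)$. Using
\eqref{sandwich} for $P_1$, and then Step 1, we get
\begin{equation}\label{step2}
g^{-1}F_P(C-R)-(3n+1)\kappa U\le F_{P'}(C)\le F_P(C+R)+3n\kappa U.
\end{equation}

\emph{Step 3: moving the capacity.} We show that
\begin{equation}\label{step3}
F_P(C+R)\le g\,F_P(C-R)+3(n+1)\kappa U.
\end{equation}
If $r=1/2$, then $R=0$ and there is nothing to prove. Otherwise let
$\nu_v=\alpha^\circ_v+\omega^\circ_v$ be the splits at scale $r/2$, so that
$\sum_v\|\omega^\circ_v\|\ge L$. Grouping terms by their first spread factor
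gives
\[
P=\alpha^\circ_1*\dots*\alpha^\circ_N+\sum_{v=1}^N\omega^\circ_v*Q_v,
\qquad
Q_v:=\alpha^\circ_1*\dots*\alpha^\circ_{v-1}*\nu_{v+1}*\dots*\nu_N.
\]
We have
$\prod_v\|\alpha^\circ_v\|\le\prod_v(1-\|\omega^\circ_v\|)\le e^{-L}\le\kappa$.
So by \eqref{markov} the first term contributes at most $3\kappa U$ to
$F_P(C+R)$. Each $Q_v$ is admissible, and $4L(r/2)=2R$. Hence
Lemma~\ref{lem:split}(c) gives
\[
F_{\omega^\circ_v*Q_v}(C+R)\le g\,F_{\omega^\circ_v*Q_v}(C-R)+3\kappa U.
\]
Summing over $v$ proves \eqref{step3}.

Since $F_P(C-R)\le F_P(C)\le F_P(C+R)$, inequalities \eqref{step2} and
\eqref{step3} give the lemma, with additive error at most
$(6n+4)\kappa U\le10n\kappa U$.
\end{proof}

It remains to analyze the second algorithm.

\begin{proof}[Proof of Lemma~\ref{lem:sweep}]
Write $R_j$ for $R_{r_j}$. At any moment, let $Q=\xi_I$, where $I$ is the set of
items not yet convolved in, and define
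\[
\Psi^+:=\sum_{j=0}^Jg^{-j}F^{r_j}_{\sigma_j*Q}(C+R_j),\qquad
\Psi^-:=\sum_{j=0}^Jg^{2j}F^{r_j}_{\sigma_j*Q}(C).
\]
Both equal $Z$ at the start, because $R_0=0$. At the end, \eqref{sandwich} gives
$\Psi^+\ge g^{-J}A$ and $\Psi^-\le g^{2J}A$. Convolving in an item leaves every
$\sigma_j*Q$ unchanged. Steps 2(a)--(c) are executed at most $nK$ times, so it
suffices to show that one execution raises $\Psi^+$ by at most $6\kappa U$ and
lowers $\Psi^-$ by at most $(4T+12)\kappa U$. Recall that $g^{2J}\le2$.

Pruning does not raise $\Psi^+$. By \eqref{markov} and \eqref{prune}, it lowers
$\Psi^-$ by at most $4T\kappa U$. By Lemma~\ref{lem:match}, replacing $\alpha$
by $\Match(\alpha)$ changes $\Psi^+$ by at most $3\kappa U$ and $\Psi^-$ by at
most $6\kappa U$.

If $j=J$, the spread part $\omega$ is discarded. This does not raise $\Psi^+$,
and by Lemma~\ref{lem:split}(b) it lowers $\Psi^-$ by at most $4\kappa U$.

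If $j<J$, then $\omega$ leaves $\sigma_j$ and $\omega'=\Thin(\omega)$ enters
$\sigma_{j+1}$. We have $R_{j+1}\le4Lr_j$ and $\lambda R_{j+1}\le1$. By
\eqref{thin}, \eqref{sandwich} and Lemma~\ref{lem:split}(c),
\begin{align*}
F^{r_{j+1}}_{\omega'*Q}(C+R_{j+1})
&\le F_{\omega*Q}(C+R_{j+1})\le g\,F_{\omega*Q}(C)+3\kappa U\\
&\le g\,F^{r_j}_{\omega*Q}(C+R_j)+3\kappa U,\\[4pt]
g^2F^{r_{j+1}}_{\omega'*Q}(C)
&\ge g\,F_{\omega*Q}(C-R_{j+1})\ge F_{\omega*Q}(C)-3\kappa U\\
&\ge F^{r_j}_{\omega*Q}(C)-3\kappa U.
\end{align*}
Multiplying the first chain by $g^{-j-1}$ shows that $\Psi^+$ rises by at most
$3\kappa U$. Multiplying the second by $g^{2j}$ shows that $\Psi^-$ falls by at
most $6\kappa U$. Adding up these changes completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CMMZ}
L.~Chen, B.~Ma, Y.~Mao, and G.~Zhang.
Approximately counting knapsack solutions in almost linear time.
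arXiv:2611.41067, 2026.

\bibitem{Dyer}
M.~Dyer.
Approximate counting by dynamic programming.
In {\em Proc.\ STOC}, 2003.

\bibitem{FJ}
W.~Feng and C.~Jin.
Approximately counting knapsack solutions in subquadratic time.
In {\em Proc.\ SODA}, 2025. arXiv:2410.22267.

\bibitem{FW}
M.~L. Fredman and D.~E. Willard.
Surpassing the information theoretic bound with fusion trees.
{\em J. Comput. Syst. Sci.}, 47(3), 1993.

\bibitem{GMW}
P.~Gawrychowski, L.~Markin, and O.~Weimann.
A faster FPTAS for \#Knapsack.
In {\em Proc.\ ICALP}, 2018. arXiv:1802.05791.

\bibitem{GKM}
P.~Gopalan, A.~Klivans, and R.~Meka.
Polynomial-time approximation schemes for knapsack and related counting
problems using branching programs.
Preprint, 2010. Combined with \cite{SVV} in {\em Proc.\ FOCS}, 2011.

\bibitem{Halman}
N.~Halman.
A deterministic fully polynomial time approximation scheme for counting integer
knapsack solutions made easy.
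{\em Theoret. Comput. Sci.}, 645, 2016.

\bibitem{JPS}
C.~Jin, J.~Park, and B.~Saha.
Faster deterministic approximation for counting knapsack.
arXiv:2610.14595, 2026.

\bibitem{JPSrand}
C.~Jin, J.~Park, and B.~Saha.
Randomized $\tO(n\eps^{-2})$-time algorithm for counting knapsack solutions, as
reported in \cite[Section~1]{CMMZ}.

\bibitem{LL}
C.~Litterer and T.~Lyons.
High order recombination and an application to cubature on Wiener space.
{\em Ann. Appl. Probab.}, 22(4), 2012.

\bibitem{MS}
B.~Morris and A.~Sinclair.
Random walks on truncated cubes and sampling 0-1 knapsack solutions.
{\em SIAM J. Comput.}, 34(1), 2004.

\bibitem{RT}
R.~Rizzi and A.~I. Tomescu.
Faster FPTASes for counting and random generation of knapsack solutions.
In {\em Proc.\ ESA}, 2014.

\bibitem{SVV}
D.~\v{S}tefankovi\v{c}, S.~Vempala, and E.~Vigoda.
A deterministic polynomial-time approximation scheme for counting knapsack
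solutions.
{\em SIAM J. Comput.}, 41(2), 2012. arXiv:1008.1687.

\end{thebibliography}

\end{document}
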